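\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\calO}{\mathcal O}
\newcommand{\calI}{\mathcal I}
\newcommand{\calW}{\mathcal W}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Mass}{Mass}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\USp}{USp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Mass formulas for abelian varieties]{Mass formulas for unpolarized abelian varieties over finite fields}
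\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Xue, Yang and Yu counted superspecial abelian surfaces over finite fields, as a step towards carrying the classical counts of elliptic curves to higher dimension. We prove three counting theorems for unpolarized abelian varieties of arbitrary dimension $g$. First, for every finite field $\F_q$, the sum of $1/|\Aut A|$ over all $g$-dimensional abelian varieties is an explicit determinant of traces of Hecke operators for $\SL_2(\Z)$. It is a polynomial in $q$ exactly when $g\le5$. Second, the number of those isogenous to a product of elliptic curves is asymptotic to $2q^{g(g+1)/2}$, and their Frobenius classes are equidistributed in $\USp(2g)$. Third, we find the asymptotic number of simple ordinary abelian varieties weighted by regulators. Their Frobenius classes obey a different law, with repulsion exponent $3$.
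\end{abstract}

\maketitle

\section{Introduction}

The letter $q$ stands for a power of a prime $p$. Abelian varieties, homomorphisms and isogenies are defined over $\F_q$, and no polarization is chosen. A sum over abelian varieties is a sum over isomorphism classes. We call an abelian variety \emph{split} if it is isogenous to a product of elliptic curves. The \emph{mass} of a set of isomorphism classes is $\sum 1/|\Aut A|$, with the convention $1/\infty=0$.

The elliptic curves over $\F_q$ have mass $q$. More generally, the weighted moments of their Frobenius traces are given by traces of Hecke operators \cite{Bi,De2,Ih}. Our aim is to extend these facts to every dimension. For principally polarized abelian varieties one can apply the Lefschetz trace formula to the moduli space $\mathcal A_g$. Unpolarized abelian varieties of dimension $g\ge2$ have no such moduli space.

Xue, Yang and Yu \cite{XYY1,XYY2} found the number of superspecial abelian surfaces over any finite field, working through the isogeny classes one at a time. They observe in \cite{XYY2} that their answer resembles the geometric side of a trace formula, and that a term-by-term computation is out of reach in high dimension. There is a general description of a single isogeny class \cite{XY}, and there are algorithms which list its members in many cases \cite{Ma}. Lipnowski and Tsimerman \cite{LT} bound the total number of $g$-dimensional abelian varieties over $\F_p$ by $p^{O(g^2)}$.

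We show that the total mass has a closed formula. Let $S_k$ be the space of cusp forms of weight $k$ for $\SL_2(\Z)$, and put
\[
 s_k(q)=\Tr(T_q\mid S_k)-p^{k-1}\Tr(T_{q/p^2}\mid S_k),
\]
where the second term is omitted if $q=p$. Set $e_0=q$, set $e_n=0$ for odd $n$, and set $e_n=-1-s_{n+2}(q)$ for even $n>0$. For $i,j\ge0$ define
\begin{equation}\label{eq:c}
 c_{ij}=\sum_{r=0}^{\min(i,j)}q^r e_{i+j-2r}.
\end{equation}

\begin{thm}\label{thm:mass}
For every $g\ge1$ and every prime power $q$, the mass of all $g$-dimensional abelian varieties over $\F_q$ is
\[
 M_g(q):=\sum_{\dim A=g}\frac1{|\Aut A|}=\det(c_{ij})_{0\le i,j<g}.
\]
It is a polynomial in $q$ if and only if $g\le5$.
\end{thm}

For example, $M_2(q)=q^3-q$ and $M_3(q)=(q^2-1)(q^4-q^2-q-1)$. Ramanujan's function $\tau$ first appears at $g=6$. Theorem~\ref{thm:char} gives a similar formula with any irreducible character of Frobenius inserted in the sum.

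Only split varieties contribute to $M_g(q)$, because all others have infinite automorphism groups. For split varieties we can remove the weights. Write the characteristic polynomial of Frobenius on $A$ as $\prod_{i=1}^g(T^2-t_iT+q)$, and put
\[
 u_A=(t_1/\sqrt q,\dots,t_g/\sqrt q)\in[-2,2]^g.
\]
Up to order, this tuple is the same as a conjugacy class in $\USp(2g)$.

\begin{thm}\label{thm:split}
Fix $g\ge1$ and $\epsilon>0$. The number of $g$-dimensional split abelian varieties over $\F_q$ is
\[
 2q^{g(g+1)/2}\bigl(1+O_{g,\epsilon}(q^{-1/2+\epsilon})\bigr).
\]
As $q\to\infty$, their classes $u_A$ become equidistributed for the Haar measure of $\USp(2g)$.
\end{thm}

The main term and the limiting law are the ones which hold for \emph{all} principally polarized abelian varieties \cite{KS}, although split varieties are rare among those. For instance, only $q^{5/2+o(1)}$ principally polarized surfaces are split \cite{AH}.

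Most isogeny classes are simple and ordinary when $q$ is large. For $A$ in such a class, $\End A$ is an order in a CM field of degree $2g$. The natural replacement for $1/|\Aut A|$ is then the covolume
\[
 m(A)=\frac{\Reg(\End A)}{|(\Aut A)_{\rm tors}|}.
\]

\begin{thm}\label{thm:simple}
Fix $g\ge2$ and a continuous symmetric function $\phi$ on $[-2,2]^g$. Let $A$ run over the simple ordinary abelian varieties of dimension $g$ over $\F_q$. As $q\to\infty$ through all prime powers,
\[
 \frac{\sum_A m(A)\phi(u_A)}{q^{g(3g+1)/4}}
 =\frac{\mathfrak S_g(q)}{(2\pi)^g g!}\int_{[-2,2]^g}\phi(u)\prod_{i<j}|u_i-u_j|^3\prod_i\sqrt{4-u_i^2}\,du+o(1).
\]
Here $\mathfrak S_g(q)$ is the product of local densities \eqref{eq:S}. It lies between two positive constants depending only on $g$.
\end{thm}

The Haar measure of $\USp(2g)$ has a density of the same shape, with the exponent $3$ replaced by $2$.

We do not obtain the unweighted number of simple abelian varieties. Already for $g=2$, removing the regulator leads to the average class number of real quadratic orders, which is the subject of a conjecture of Hooley \cite{Hoo}. Nor does Theorem~\ref{thm:simple} treat the non-ordinary simple classes.

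The key step for Theorem~\ref{thm:mass} is to read Milne's formula for $\Ext^1$ \cite{Mi} as a product rule for masses. It turns $M_g(q)$ into a sum of squared Vandermonde determinants over tuples of elliptic curves, which Heine's identity from the theory of orthogonal polynomials evaluates. Local forms of the product rule appear in \cite[Proposition 4.9]{Yun} and \cite[\S3]{LT}, and resultants play a similar role in Horozov's computation of Euler characteristics of arithmetic groups \cite{Hor}. Theorem~\ref{thm:simple} rests on Yun's zeta function of an order \cite{Yun} and on the Chebotarev theorem of Lemke Oliver and Smith \cite{LS}. Product formulas for polarized isogeny classes are due to Gekeler \cite{Ge} and to Achter, Altu\u g, Garcia and Gordon \cite{AAGG}; see \cite{MY} for sums of them.

Section~\ref{sec:ext} contains the product rule, and Section~\ref{sec:mass} the exact formulas. Theorems~\ref{thm:split} and~\ref{thm:simple} are proved in Sections~\ref{sec:split} and~\ref{sec:simple}. One analytic estimate is postponed to Section~\ref{sec:euler}. Implied constants may depend on $g$, but never on $q$.

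\section{Extensions of abelian varieties}\label{sec:ext}

With $t_1,\dots,t_g$ as above, put $h_A(x)=\prod_i(x-t_i)\in\Z[x]$. By Tate's theorem \cite{Ta}, $h_A$ determines the isogeny class of $A$. Let $\calI(h)$ be the finite set of isomorphism classes with $h_A=h$, and let $\Mass(h)$ be its mass. In this section we express $\Mass(h)$ in terms of elliptic curves.

\subsection{The product rule}
Extensions are taken in the category of commutative group schemes of finite type over $\F_q$. An extension of one abelian variety by another is an abelian variety.

\begin{thm}[{Milne \cite[Theorem 3]{Mi}}]\label{thm:milne}
Let $B$ and $C$ be abelian varieties of dimensions $b$ and $c$, with Frobenius eigenvalues $\beta_j$ and $\gamma_i$. Then $\Ext^1(C,B)$ is finite, and
\[
 |\Ext^1(C,B)|\cdot D=q^{bc}\prod_{\gamma_i\ne\beta_j}|1-\gamma_i/\beta_j|.
\]
Here the positive integer $D$ is the absolute value of the determinant of the trace pairing $\Hom(C,B)\times\Hom(B,C)\to\Z$, and $D=1$ if these groups vanish.
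\end{thm}

\begin{cor}\label{cor:ext}
We have $|\Ext^1(C,B)|\le(16q)^{bc}$. If $h_B$ and $h_C$ are coprime, then $|\Ext^1(C,B)|=\Res(h_B,h_C)^2$.
\end{cor}

\begin{proof}
The product has at most $4bc$ factors, each at most $2$. This gives the inequality. In the coprime case $D=1$ and no factor is omitted. Let $s=\beta+\bar\beta$ and $t=\gamma+\bar\gamma$ be roots of $h_B$ and $h_C$. Then
\[
 (1-\gamma/\beta)(1-\bar\gamma/\beta)=(s-t)/\beta .
\]
So the four factors attached to $(s,t)$ have product $(s-t)^2/q$.
\end{proof}

\begin{prop}\label{prop:prod}
If $h_1,h_2$ are coprime and $\calI(h_1),\calI(h_2)$ are nonempty, then
\[
 \Mass(h_1h_2)=\Res(h_1,h_2)^2\,\Mass(h_1)\,\Mass(h_2).
\]
\end{prop}

\begin{proof}
Every $A\in\calI(h_1h_2)$ has an abelian subvariety $B\in\calI(h_1)$, with quotient $C\in\calI(h_2)$. There is no nonzero homomorphism between a member of $\calI(h_1)$ and a member of $\calI(h_2)$. Hence $B$ is unique, and $\Aut A$ embeds in $\Gamma=\Aut B\times\Aut C$. The classes $A$ with given $(B,C)$ therefore correspond to the orbits of $\Gamma$ on $\Ext^1(C,B)$, and $\Aut A$ is the stabilizer. If $\Gamma$ is finite, these classes have mass $|\Ext^1(C,B)|/|\Gamma|$. If $\Gamma$ is infinite, so is every stabilizer, and the same formula holds. Now sum over $(B,C)$ and apply Corollary~\ref{cor:ext}.
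\end{proof}

\subsection{Finiteness of $\Aut A$}

\begin{lem}\label{lem:finite}
The group $\Aut A$ is finite if and only if $A$ is isogenous to a product of pairwise non-isogenous elliptic curves.
\end{lem}

\begin{proof}
Suppose $A$ has an isotypic factor of dimension $d\ge2$, with Frobenius $\pi$. Its endomorphism algebra is central simple of degree $2d/[\Q(\pi):\Q]$ over $\Q(\pi)$ by \cite{Ta}. It thus contains a field of degree $2d\ge4$. Every order in such a field has infinitely many units, so $\Aut A$ is infinite. If there is no such factor, the preceding proof embeds $\Aut A$ in a product of automorphism groups of elliptic curves.
\end{proof}

Let $w(t)$ be the mass of the elliptic curves with trace $t$. By Lemma~\ref{lem:finite} and Proposition~\ref{prop:prod}, $\Mass(h)$ vanishes unless $h=\prod_i(x-t_i)$ with distinct integers $t_i$, and in that case
\begin{equation}\label{eq:vandermonde}
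 \Mass(h)=\prod_i w(t_i)\prod_{i<j}(t_i-t_j)^2 .
\end{equation}

\section{The mass $M_g(q)$}\label{sec:mass}

From now on we write $N=g(g+1)/2$.

\subsection{The general formula}
Let $U_n$ be the monic polynomial of degree $n$ defined by
\[
 U_n(2\sqrt q\cos\theta)=q^{n/2}\,\frac{\sin(n+1)\theta}{\sin\theta}.
\]
The Eichler--Selberg trace formula, in its form for elliptic curves over finite fields, states that
\begin{equation}\label{eq:ES}
 \sum_t w(t)U_n(t)=e_n\qquad(n\ge0)
\end{equation}
for every prime power $q$; see \cite{De2,Ih,KP}. The Clebsch--Gordan rule reads $U_iU_j=\sum_{r=0}^{\min(i,j)}q^rU_{i+j-2r}$. Together they give
\begin{equation}\label{eq:gram}
 c_{ij}=\sum_t w(t)U_i(t)U_j(t).
\end{equation}

For $\lambda=(\lambda_1\ge\dots\ge\lambda_g\ge0)$, let $\chi_\lambda$ be the irreducible character of $\USp(2g)$ with highest weight $\lambda$. Put $|\lambda|=\sum\lambda_i$ and $l_i=\lambda_i+g-i$.

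\begin{thm}\label{thm:char}
For all $g$, $q$ and $\lambda$,
\[
 q^{|\lambda|/2}\sum_{\dim A=g}\frac{\chi_\lambda(u_A)}{|\Aut A|}=\det\bigl(c_{l_i,\,g-j}\bigr)_{1\le i,j\le g}.
\]
\end{thm}

\begin{proof}
Since the $U_n$ are monic, $\det(U_{g-i}(t_j))=\prod_{i<j}(t_i-t_j)$. For distinct $t_j$, Weyl's character formula says that
\[
 q^{|\lambda|/2}\chi_\lambda(u_A)=\det(U_{l_i}(t_j))\big/\det(U_{g-i}(t_j)).
\]
By \eqref{eq:vandermonde}, the left side of the theorem is therefore
\[
 \sum_{t_1<\dots<t_g}\det(U_{l_i}(t_j))\,\det(U_{g-i}(t_j))\prod_j w(t_j).
\]
The Cauchy--Binet formula and \eqref{eq:gram} identify this with the right side.
\end{proof}

The case $\lambda=0$ is the formula of Theorem~\ref{thm:mass}.

\subsection{Explicit formulas for $M_g(q)$}
We have $c_{ij}=0$ when $i+j$ is odd. Hence $M_g=D_gD_{g-1}$, where $D_0=1$ and $D_g$ is the principal minor of $(c_{ij})$ on the indices $g-1,g-3,\dots$. As $S_k=0$ for $k<12$, expanding the minors gives
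\begin{align*}
 D_1&=q,\qquad D_2=q^2-1,\qquad D_3=q^4-q^2-q-1,\\
 D_4&=q^6-2q^4-q^3-q^2-q,\\
 D_5&=q^9-2q^7-2q^6-2q^5-q^4-q^3-q^2,\\
 D_6&=q^{12}-3q^{10}-2q^9-q^8-q^7-q^5-q^4-s_{12}(q)D_4 .
\end{align*}
So $M_g(q)$ is a polynomial for $g\le5$. Part (3) of the next corollary completes the proof of Theorem~\ref{thm:mass}.

\begin{cor}\label{cor:asymp}
\begin{enumerate}
\item The series $\exp\bigl(\sum_{a\ge1}M_g(q^a)T^a/a\bigr)$ is a rational function of $T$.
\item We have $M_g(q)=q^N+O(q^{N-1/2})$. For $\lambda\ne0$,
\[
 \sum_{\dim A=g}\frac{\chi_\lambda(u_A)}{|\Aut A|}=O_\lambda(q^{N-1/2}).
\]
\item If $g\ge6$ and $p$ is any prime, no polynomial in $q$ agrees with $M_g(q)$ at all powers of $p$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $s_k(p^a)=\sum\alpha^a$, where $\alpha$ runs over the $2\dim S_k$ roots of the Hecke polynomials at $p$ of the eigenforms in $S_k$. So $a\mapsto M_g(p^a)$ is an integral combination of exponentials, which gives (1).

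By Deligne \cite{De3}, $|\alpha|=p^{(k-1)/2}$. Hence \eqref{eq:c} gives
\begin{equation}\label{eq:normalized}
 q^{-1-(i+j)/2}c_{ij}=\delta_{ij}+O_{i,j}(q^{-1/2}).
\end{equation}
Normalizing the entries in this way divides the determinant in Theorem~\ref{thm:char} by $q^{N+|\lambda|/2}$. If $\lambda=0$, the normalized matrix is the identity up to $O(q^{-1/2})$. If $\lambda\ne0$, then $l_1\ge g$, so its first row is $O_\lambda(q^{-1/2})$. This proves (2).

Keeping the first-order terms on the diagonal in \eqref{eq:normalized}, we find
\[
 \sqrt q\,\bigl(1-q^{-N}M_g(q)\bigr)=\sum_{m=1}^{g-1}(g-m)\,\frac{s_{2m+2}(q)}{q^{m+1/2}}+O(q^{-1/2}).
\]
For $q=p^a$ the sum has the form $\sum_j n_j\zeta_j^a$, with positive integers $n_j$ and $|\zeta_j|=1$. It is nonempty when $g\ge6$, since $S_{12}\ne0$. By simultaneous approximation it is close to $\sum_j n_j$ for infinitely many $a$. If $M_g$ were a polynomial, it would be monic of degree $N$ by (2), and the left side would tend to $0$.
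\end{proof}

\begin{rem}
By \eqref{eq:vandermonde}, $M_g(q)=0$ exactly when $g$ exceeds the number of isogeny classes of elliptic curves over $\F_q$. Over $\F_2$ there are five, with traces $-2,\dots,2$ and masses $\frac14,\frac12,\frac12,\frac12,\frac14$. Thus $M_5(2)=288^2/128=648$, in agreement with $D_4=18$ and $D_5=36$. The vanishing of $M_6(2)$ says that $-432-18\tau(2)=0$, that is, $\tau(2)=-24$.
\end{rem}

The same method applies to the conjugacy classes of \cite{XYY2}. Let $\calO$ be a maximal order in the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. For $d\ge2$ and square $q$, the classes of elements of finite order in $\GL_d(\calO)$ correspond to the $d$-dimensional superspecial abelian varieties \cite[Proposition 1.1]{XYY2}. Put
\[
 \omega_{\pm2}=\frac{p-1}{24},\qquad \omega_{\pm1}=\frac16\Bigl(1-\Bigl(\frac{-3}p\Bigr)\Bigr),\qquad \omega_0=\frac14\Bigl(1-\Bigl(\frac{-4}p\Bigr)\Bigr).
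\]

\begin{prop}
Let $d\ge2$, and let $x$ run over the conjugacy classes of elements of finite order in $\GL_d(\calO)$, with centralizer $Z(x)$. Then
\[
 \sum_x\frac1{|Z(x)|}=\det\Bigl(\sum_{u=-2}^2\omega_u u^{i+j}\Bigr)_{0\le i,j<d}.
\]
\end{prop}

\begin{proof}
All right $\calO$-lattices are projective, and those of rank $d\ge2$ are free by Eichler's theorem. So the left side is the mass of the pairs $(L,x)$, with $L$ of rank $d$ and $x$ an automorphism of finite order. As in Lemma~\ref{lem:finite}, a pair contributes only if $L\otimes\Q$ is a sum of $x$-stable lines on which $x$ has distinct reduced traces. By Eichler's mass and embedding formulas, the pairs of rank one and trace $u$ have mass $\omega_u$. The extensions of $(L_2,x_2)$ by $(L_1,x_1)$ form the cokernel of $f\mapsto x_1f-fx_2$ on $\Hom_\calO(L_2,L_1)$. Each pair of lines, of traces $u_1$ and $u_2$, contributes $(u_1-u_2)^2$ to the determinant of this map. Thus \eqref{eq:vandermonde} holds with $\omega_u$ in place of $w(t)$, and the Cauchy--Binet formula finishes the proof.
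\end{proof}

\section{Computations in the split case}\label{sec:split}

To pass from masses to cardinalities, we show that almost every split variety has only the automorphisms $\pm1$. We use three facts about elliptic curves over $\F_q$ \cite{Sc}. There are $O(q)$ of them. Each isogeny class contains $O_\epsilon(q^{1/2+\epsilon})$. Only $O(1)$ have $j\in\{0,1728\}$, and all others have automorphism group $\{\pm1\}$.

A split variety $A$ has a flag $0=A_0\subset\dots\subset A_g=A$ whose quotients $E_i=A_i/A_{i-1}$ are elliptic curves. By Corollary~\ref{cor:ext} and induction,
\begin{equation}\label{eq:flag}
 \#\{A\text{ having a flag with quotients }E_1,\dots,E_g\}\le(16q)^{g(g-1)/2}.
\end{equation}
In particular, there are $O(q^N)$ split varieties of dimension $g$.

\begin{prop}\label{prop:extra}
The number of $g$-dimensional split varieties $A$ with $\Aut A\ne\{\pm1\}$ is $O_\epsilon(q^{N-1/2+\epsilon})$.
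\end{prop}

\begin{proof}
Consider first the tuples $(E_1,\dots,E_g)$ in which two curves are isogenous, or some curve is isogenous to one with $j\in\{0,1728\}$. There are $O_\epsilon(q^{g-1/2+\epsilon})$ such tuples. By \eqref{eq:flag} they account for $O_\epsilon(q^{N-1/2+\epsilon})$ varieties.

For every other $A$, the group $\Aut A$ embeds in $\prod_i\Aut E_i=\{\pm1\}^g$. Suppose that it contains $\sigma\ne\pm1$. Put $B=(1+\sigma)A$ and $C=A/B$. These are split, of dimensions $b,c\ge1$, and $\sigma$ acts by $1$ on $B$ and by $-1$ on $C$. The class of $A$ in $\Ext^1(C,B)$ is therefore killed by $2$.

The group $\Ext^1(C,B)[2]$ is a quotient of $\Hom(C[2],B)=\Hom(C[2],B[2])$. If $p$ is odd, $B[2]$ and $C[2]$ are \'etale. If $p=2$, every $E_i$ is ordinary because $j(E_i)\ne0$, so $B[2]$ and $C[2]$ are products of an \'etale and a multiplicative group. In both cases $|\Hom(C[2],B[2])|\le2^{4bc}$. The number of pairs $(B,C)$ is $O(q^{b(b+1)/2+c(c+1)/2})=O(q^{N-bc})$. So there are $O(q^{N-1})$ such $A$.
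\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
By Lemma~\ref{lem:finite} and Proposition~\ref{prop:extra}, for every $\lambda$,
\[
 \sum_{A\text{ split}}\chi_\lambda(u_A)=2\sum_{\dim A=g}\frac{\chi_\lambda(u_A)}{|\Aut A|}+O_{\lambda,\epsilon}(q^{N-1/2+\epsilon}).
\]
Apply Corollary~\ref{cor:asymp}(2). The case $\lambda=0$ gives the count. The other cases give equidistribution, by the Peter--Weyl theorem.
\end{proof}

\section{Computations in the simple case}\label{sec:simple}

Assume from now on that $g\ge2$ and that $q$ is large. Let $\calW_q$ be the set of monic $h\in\Z[x]$ of degree $g$ with $g$ distinct roots in $(-2\sqrt q,2\sqrt q)$. We write $\E$ and $\Pr$ for average and proportion over $\calW_q$. By the Honda--Tate theorem, the simple ordinary isogeny classes are the $\calI(h)$ with $h\in\calW_q$ irreducible and $p\nmid h(0)$.

\subsection{The local factors}
For monic $h$ of degree $g$ put
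\[
 R_h=\Z[X,Y]/(XY-q,\ h(X+Y)),\qquad \Delta(h)=\disc(h)^2\,h(2\sqrt q)\,h(-2\sqrt q).
\]
The ring $R_h$ is obtained from $\Z[x]/(h)$ by adjoining a root of $X^2-xX+q$. So it is a Gorenstein ring, free of rank $2g$ over $\Z$, with discriminant $\Delta(h)$. We use the same notation over $\Z_\ell$.

Let $\ell$ be a prime, and let $h\in\Z_\ell[x]$ be monic of degree $g$ with $\Delta(h)\ne0$. Let $v_\ell$ be the $\ell$-adic valuation of $\Delta(h)$, and $b_k$ the number of ideals of index $\ell^k$ in $R_h$. Define
\[
 \nu_\ell(h)=(1-\ell^{-1})\sum_{k\ge0}b_k\ell^{-k},
\]
except that $\nu_p(h)=0$ if $p\mid h(0)$. With the Haar probability measure on the coefficients of $h$, the constant in Theorem~\ref{thm:simple} is
\begin{equation}\label{eq:S}
 \mathfrak S_g(q)=\prod_\ell\sigma_\ell,\qquad \sigma_\ell=\int_{\Z_\ell^g}\nu_\ell(h)\,dh .
\end{equation}

By \cite[Theorem 2.5]{Yun},
\begin{equation}\label{eq:yun}
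 \sum_k b_kT^k=\frac{P(T)}{V(T)},\qquad V(T)=\prod_{\mathfrak l}(1-T^{f_{\mathfrak l}}).
\end{equation}
Here $\mathfrak l$ runs over the maximal ideals of the normalization of $R_h$, and $f_{\mathfrak l}$ is the residue degree. The polynomial $P\in1+T\Z[T]$ has degree twice the colength of $R_h$ in its normalization, so $\deg P\le v_\ell$. Put $\rho_\ell(h)=P(1/\ell)$.

Finally, let $a_\ell(h)+1$ be the number of ring homomorphisms $R_h\to\F_\ell$. Then $|a_\ell|\le2g$, and $a_\ell$ depends only on $h\bmod\ell$. If $\ell\ne p$, the curve $XY=q$ has $\ell-1$ points over $\F_\ell$. Hence
\begin{equation}\label{eq:mean}
 \text{the mean of $a_\ell$ over all monic $h\bmod\ell$ is }-1/\ell\qquad(\ell\ne p).
\end{equation}

\begin{lem}\label{lem:local}
Assume that $p\nmid h(0)$ if $\ell=p$, and write $v=v_\ell$. There is a constant $C=C(g)$ for which the following hold.
\begin{enumerate}
\item $\rho_\ell\le e^{Cv/\ell}$, and $\rho_\ell\ll_\epsilon e^{\epsilon v}$ for every $\epsilon>0$.
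\item $|\log\nu_\ell-a_\ell/\ell|\le C(\ell^{-2}+v/\ell)$.
\item If $h'\equiv h\pmod{\ell^{v+2g}}$, then $\nu_\ell(h')=\nu_\ell(h)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $v=0$, then $R_h$ is maximal, $P=1$, and exactly $a_\ell+1$ of the $f_{\mathfrak l}$ equal $1$. Parts (1) and (2) follow in this case.

Let $v\ge1$. Since $\deg P\le v$, equation \eqref{eq:yun} gives
\[
 \rho_\ell\le(1+\ell^{-1})^{2g}\,\Sigma,\qquad \Sigma=\sum_{k\le v}b_k\ell^{-k}.
\]
We bound $\Sigma$ by Yun's method. If $\ell\ne p$, then $R_h$ is generated by $X$ over $\Z_\ell$. If $\ell=p$, then $x$ is a unit modulo $h$, and Hensel's lemma gives $R_h\cong(\Z_p[x]/(h))^2$. In both cases $R_h$ is a product of at most $2g$ local rings, each a quotient of a power series ring in one variable over $W(\F_Q)$ for some $Q=\ell^f$. By \cite[Proposition 4.13]{Yun}, the ideals of that power series ring have generating function $\prod_{j\ge1}(1-Q^{j-1}T^{fj})^{-1}$. So $\sum_k b_k\ell^{-k}Z^k$ is dominated, coefficient by coefficient, by a product of at most $2g$ series of the form
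\[
 \prod_{j\ge1}(1-Q^{-1}Z^{fj})^{-1}.
\]
Dropping the factors with $j>v$ and setting $Z=1$ gives $\Sigma\le(1-\ell^{-1})^{-2gv}\le e^{4gv/\ell}$. Setting $Z=e^{-\epsilon}$ gives $\Sigma\ll_\epsilon e^{\epsilon v}$. This proves (1). Part (2) follows from
\[
 1-\ell^{-1}\le\nu_\ell\le(1-\ell^{-1})^{-2g}\rho_\ell .
\]

For (3), note that $\Delta(h')$ also has valuation $v$, and that $b_k$ depends only on $h\bmod\ell^k$. Let $P',V'$ be the polynomials attached to $h'$. Then $PV'-P'V$ has degree at most $v+2g$ and is divisible by $T^{v+2g+1}$. It is therefore zero.
\end{proof}

\subsection{The weighted size of an isogeny class}
For $h\in\calW_q$ put $\nu^{(z)}(h)=\prod_{\ell\le z}\nu_\ell(h)$. If $h$ is irreducible and $p\nmid h(0)$, let $K=R_h\otimes\Q$, and let $\kappa_K$ be the residue of $\zeta_K$ at $1$. By \eqref{eq:yun} and Mertens' theorem for $K$,
\begin{equation}\label{eq:nu}
 \nu(h):=\lim_{z\to\infty}\nu^{(z)}(h)=\kappa_K\prod_\ell\rho_\ell(h).
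\end{equation}
For all other $h\in\calW_q$ set $\nu(h)=0$.

\begin{prop}\label{prop:class}
If $h\in\calW_q$ is irreducible and $p\nmid h(0)$, then
\[
 \sum_{A\in\calI(h)}m(A)=(2\pi)^{-g}\,|\Delta(h)|^{1/2}\,\nu(h).
\]
\end{prop}

\begin{proof}
By Deligne \cite{De1}, $\calI(h)$ is the set of classes of fractional $R_h$-ideals $L$, invertible or not, and $\End A$ is the multiplier ring of $L$. So
\[
 m(A)=[\calO_K^\times:\Aut L]\,\Reg(\calO_K)\big/|(\calO_K^\times)_{\rm tors}| .
\]
Yun's class number formula \cite[Theorem 1.2]{Yun}, applied to the Gorenstein order $R_h$, says that $(2\pi)^g$ times the sum of these numbers is the residue at $s=1$ of $|\Delta(h)|^{s/2}\sum_{J}[R_h:J]^{-s}$. Here $J$ runs over the nonzero ideals of $R_h$. By \eqref{eq:yun} and \eqref{eq:nu}, that residue is $|\Delta(h)|^{1/2}\nu(h)$.
\end{proof}

\subsection{Summation over isogeny classes}
Write $h=x^g+h_1x^{g-1}+\dots+h_g$. Then $h\in\calW_q$ exactly when $(h_iq^{-i/2})_i$ lies in a fixed bounded open set $\Omega$. The boundary of $\Omega$ is the image of the boundary of a simplex under a polynomial map, so its $\delta$-neighbourhood has volume $O(\delta)$ for $\delta\le1$. A residue class modulo $d$ rescales to a grid of mesh at most $d/\sqrt q$. Therefore $|\calW_q|\sim\mathrm{vol}(\Omega)\,q^{N/2}$, and for every monic $h^*$ of degree $g$,
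\begin{equation}\label{eq:equi}
 \Pr(h\equiv h^*\bmod d)=d^{-g}\bigl(1+O(d/\sqrt q)\bigr)\qquad(d\le q^{1/4}).
\end{equation}

\begin{lem}\label{lem:div}
Put $\vartheta=1/(g(2g+1))$. Then $\Pr(m\mid\Delta(h))\ll m^{-\vartheta}$ for all $m\ge1$. The set $\{h\in\Z_\ell^g:v_\ell\ge k\}$ has measure $O(\ell^{-\vartheta k})$.
\end{lem}

\begin{proof}
Fix $h_1,\dots,h_{g-1}$. Then $\Delta$ is an integral polynomial in $h_g$ of degree $2g$, with leading coefficient $g^{2g}$. Suppose that $m$ divides its values at integers $n_0<\dots<n_{2g}$. By Lagrange interpolation, $m$ divides $g^{2g}\prod_{i<j}(n_j-n_i)$, so $n_{2g}-n_0\gg m^\vartheta$. An interval of length $H$ thus contains $O(1+Hm^{-\vartheta})$ values of $h_g$ with $m\mid\Delta$. Taking $H=m=\ell^k$ gives the second claim. On $\calW_q$ we have $0<|\Delta|\ll q^{g^2}$. For the first claim we may therefore assume $m^\vartheta\ll q^{1/2}$, and then we take $H\asymp q^{g/2}$.
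\end{proof}

For the rest of the paper, fix $\epsilon>0$ with $e^{4\epsilon}<2^\vartheta$.

\begin{lem}\label{lem:S}
The product \eqref{eq:S} converges uniformly in $q$, and $\mathfrak S_g(q)\asymp1$.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:local}(1) and~\ref{lem:div}, $(1-\ell^{-1})^2\le\sigma_\ell\ll1$. For $\ell>C/\epsilon$, Lemma~\ref{lem:local}(2) gives
\[
 \nu_\ell=1+a_\ell/\ell+O(\ell^{-2}+\ell^{-1}v_\ell e^{\epsilon v_\ell}),
\]
unless $\ell=p$ divides $h(0)$. Integrating, and using \eqref{eq:mean} and Lemma~\ref{lem:div}, we get $\sigma_\ell=1+O(\ell^{-1-\vartheta})$ for $\ell\ne p$, and $\sigma_p=1+O(1/p)$.
\end{proof}

The following estimate is proved in Section~\ref{sec:euler}.

\begin{prop}\label{prop:trunc}
$\displaystyle\lim_{z\to\infty}\limsup_{q\to\infty}\E\,|\nu-\nu^{(z)}|=0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
For $h\in\calW_q$ with roots $\sqrt q\,u_i$, put
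\[
 \psi(h)=\phi(u)\prod_{i<j}(u_i-u_j)^2\prod_i\sqrt{4-u_i^2}=q^{-g^2/2}|\Delta(h)|^{1/2}\phi(u).
\]
This is a fixed continuous function on the closure of $\Omega$. By Proposition~\ref{prop:class},
\[
 \sum_A m(A)\phi(u_A)=(2\pi)^{-g}q^{g^2/2}\sum_{h\in\calW_q}\psi(h)\nu(h).
\]

Fix $z$ and $k$, and modify $\nu^{(z)}$ by setting it to zero when $v_\ell>k$ for some $\ell\le z$. By Lemma~\ref{lem:local}, the modified function is bounded independently of $q$, and periodic modulo $\prod_{\ell\le z}\ell^{k+2g}$. On each residue class, the sum of $\psi$ is a Riemann sum. By Lemmas~\ref{lem:local}(1) and~\ref{lem:div}, the modification changes both $\E\,\nu^{(z)}$ and $\prod_{\ell\le z}\sigma_\ell$ by an amount which tends to $0$ as $k\to\infty$, uniformly in $q$. Hence
\[
 q^{-N/2}\sum_{h\in\calW_q}\psi(h)\nu^{(z)}(h)=\prod_{\ell\le z}\sigma_\ell\int_\Omega\psi+o(1)\qquad(q\to\infty).
\]
By Proposition~\ref{prop:trunc} and Lemma~\ref{lem:S}, the same holds with $\nu$ on the left and $\mathfrak S_g(q)$ on the right. The map from roots to coefficients is $g!$ to one, with Jacobian $\prod_{i<j}|u_i-u_j|$. Since $g^2/2+N/2=g(3g+1)/4$, the theorem follows.
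\end{proof}

\section{Averages of certain Euler products}\label{sec:euler}

This section proves Proposition~\ref{prop:trunc}. We divide the primes at $y=(\log q)^B$, where $B=B(g)\ge3$ is chosen in the proof of Lemma~\ref{lem:large}. The primes up to $y$ are treated by moments, and the others by the following result.

\begin{thm}[{Lemke Oliver and Smith \cite[\S1.2]{LS}}]\label{thm:LS}
Fix $d\ge2$ and $0<\delta<1$. There is a constant $c=c(d,\delta)>0$ with the following property. For $D\ge3$, all but $O_{d,\delta}(D^{2\delta})$ nontrivial Galois extensions $L/\Q$ of degree at most $d$ and absolute discriminant at most $D$ satisfy
\[
 \Bigl|\sum_{\ell\le H}\chi(\mathrm{Frob}_\ell)\Bigr|\le\frac{H}{\log H}\exp\bigl(-c\sqrt{\log H}\bigr)
\]
for all $H\ge(\log D)^{2+d/(2\delta)}$ and all faithful irreducible characters $\chi$ of $\Gal(L/\Q)$. Ramified primes are omitted from the sum.
\end{thm}

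\begin{lem}\label{lem:large}
There is a set $\mathcal B\subset\calW_q$, of proportion $O_r((\log q)^{-r})$ for every $r$, with the following property. Every $h\notin\mathcal B$ is irreducible, and if $p\nmid h(0)$ then $\nu(h)=(1+o(1))\nu^{(y)}(h)$, uniformly in $h$.
\end{lem}

\begin{proof}
Consider three types of squarefree monic polynomials of degree $g$ over $\F_\ell$:
\begin{enumerate}
\item[(a)] irreducible ones;
\item[(b)] products of a linear factor and an irreducible factor of degree $g-1$;
\item[(c)] products $\prod_i(x-t_i)$ with $t_i\in\F_\ell$, where $t_1^2-4q$ is a nonsquare and the other $t_i^2-4q$ are nonzero squares.
\end{enumerate}
For $\ell\ne p$ larger than a constant, each type has density bounded below in terms of $g$. The product of the primes up to $\frac18\log q$ is at most $q^{1/4}$. By \eqref{eq:equi}, the proportion of $h$ for which some type occurs modulo none of these primes $\ell\ne p$ is $O(\exp(-c_1\log q/\log\log q))$, with $c_1>0$. Put these $h$ in $\mathcal B$.

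Any other $h$ is irreducible. Let $L_1$ be its splitting field, and let $L_2$ be that of $T^gh(T+q/T)=\prod_i(T-\alpha_i)(T-\bar\alpha_i)$. By (a) and (b), $\Gal(L_1/\Q)$ is doubly transitive on the roots of $h$. By (c) and transitivity, $\Gal(L_2/\Q)$ contains every transposition $(\alpha_i\ \bar\alpha_i)$. The permutation character on the $2g$ roots is $1+\chi_1+\chi_2$, where $1+\chi_1$ is the permutation character on the roots of $h$, and $\chi_2$ is afforded by the span of the vectors $[\alpha_i]-[\bar\alpha_i]$. Double transitivity makes $\chi_1$ irreducible. The transpositions act on these $g$ vectors through distinct characters, which are permuted transitively, so $\chi_2$ is irreducible too. Each $\chi_i$ is faithful on $\Gal(L_i/\Q)$.

Both fields have degree at most $d=2^gg!$, and absolute discriminant at most $D=q^{C_1}$ for some $C_1=C_1(g)\ge1$. Apply Theorem~\ref{thm:LS} with $\delta=1/(16C_1)$, and put $B=3+d/(2\delta)$. There are $O(q^{1/8})$ exceptional fields, each with $O(1)$ subfields. Two distinct integers of a totally real field differ by at least $1$ in some embedding. So such a field of degree $g$ has $O(q^{g/2})$ integers with all conjugates in $[-2\sqrt q,2\sqrt q]$. The $h$ for which $L_1$ or $L_2$ is exceptional therefore have proportion $O(q^{1/8+g/2-N/2})=O(q^{-3/8})$. Add them to $\mathcal B$.

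Let $h\notin\mathcal B$ with $p\nmid h(0)$. For $\ell\nmid\Delta(h)$ we have $a_\ell=(\chi_1+\chi_2)(\mathrm{Frob}_\ell)$. Also $\sum_{\ell>y}v_\ell/\ell\ll(\log q)/y=o(1)$. Partial summation gives $\sum_{\ell>y}a_\ell/\ell=o(1)$, and Lemma~\ref{lem:local}(2) gives $\sum_{\ell>y}\log\nu_\ell=o(1)$.
\end{proof}

Put $\eta_\ell=\min(\epsilon,C/\ell)$, and define on $\calW_q$
\[
 G=\exp\Bigl(\sum_\ell\eta_\ell v_\ell\Bigr),\qquad X_z=\sum_{\ell\le z,\ \ell\ne p}\frac{a_\ell}\ell .
\]
Use the second bound of Lemma~\ref{lem:local}(1) for the finitely many $\ell\le C/\epsilon$, and the other bounds of that lemma for the remaining primes. With \eqref{eq:nu} and Landau's bound $\kappa_K\ll(\log|\disc K|)^{2g-1}$, this gives
\begin{equation}\label{eq:major}
 \nu^{(z)}\ll G\,e^{X_z},\qquad \nu\ll(\log q)^{2g-1}G .
\end{equation}

\begin{lem}\label{lem:moments}
We have $\E\,G^4\ll1$, and $\E\,(\nu^{(z)})^2\ll1$ uniformly for $z\le y$.
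\end{lem}

\begin{proof}
Write $G^4=\sum_{m\mid\Delta}f(m)$, where $f$ is multiplicative and
\[
 0\le f(\ell^j)=e^{4j\eta_\ell}-e^{4(j-1)\eta_\ell}\le4C\ell^{-1}e^{4j\epsilon}.
\]
By Lemma~\ref{lem:div} and the choice of $\epsilon$,
\[
 \E\,G^4\ll\sum_m f(m)m^{-\vartheta}=\prod_\ell\bigl(1+O(\ell^{-1-\vartheta})\bigr)\ll1 .
\]
By \eqref{eq:major} and the Cauchy--Schwarz inequality, it remains to bound $\E\,e^{4X_z}$.

Put $\xi_\ell=e^{4a_\ell/\ell}-1$. Then $|\xi_\ell|\le C_2/\ell$ with $C_2=C_2(g)$, and by \eqref{eq:mean} the mean of $\xi_\ell$ over $h\bmod\ell$ is $O(\ell^{-2})$. Expand $e^{4X_z}=\sum_n\prod_{\ell\mid n}\xi_\ell$, over the squarefree $n$ composed of primes $\ell\le z$ other than $p$. By \eqref{eq:equi}, the terms with $n\le q^{1/8}$ have total average at most $\prod_\ell(1+O(\ell^{-2}))+O(q^{-1/4})$. For the other terms, take $\eta=1/\log y$. Their sum is pointwise at most
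\[
 q^{-\eta/8}\prod_{\ell\le y}(1+C_2\ell^{\eta-1})\ll\exp\Bigl(-\frac{\log q}{8\log y}\Bigr)(\log y)^{3C_2}=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trunc}]
We first show that $\E\,|\nu-\nu^{(y)}|\to0$. By \eqref{eq:major}, Lemma~\ref{lem:moments} and the Cauchy--Schwarz inequality, the set $\mathcal B$ contributes $O((\log q)^{2g-1}\Pr(\mathcal B)^{1/2})=o(1)$. By Lemmas~\ref{lem:large} and~\ref{lem:moments}, the $h\notin\mathcal B$ with $p\nmid h(0)$ contribute $o(1)$. On the set where $p\mid h(0)$ we have $\nu=0$, and also $\nu^{(y)}=0$ if $p\le y$. This set has proportion $O(1/p+q^{-g/2})=O(1/p)$. So it contributes $O(y^{-1/2})$ if $p>y$.

It remains to compare $\nu^{(y)}$ with $\nu^{(z)}$. Put $\Pi=\prod_{z<\ell\le y}\nu_\ell$, so that $\nu^{(y)}=\Pi\,\nu^{(z)}$. We have $\Pi=0$ only if $p>z$ and $p\mid h(0)$, which has proportion $O(1/z)$. Otherwise Lemma~\ref{lem:local}(2) gives
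\[
 |\log\Pi|\le|X_y-X_z|+O(1/z)+C\sum_{\ell>z}v_\ell/\ell .
\]
By \eqref{eq:mean} and \eqref{eq:equi}, $\E\,(X_y-X_z)^2\ll1/z+y^2/\sqrt q$. By Lemma~\ref{lem:div}, $\E\sum_{\ell>z}v_\ell/\ell\ll z^{-\vartheta}$. Hence, for every $\gamma>0$,
\[
 \lim_{z\to\infty}\limsup_{q\to\infty}\Pr(|\Pi-1|>\gamma)=0 .
\]
Lemma~\ref{lem:moments} gives $\E\,|\nu^{(y)}-\nu^{(z)}|\ll\gamma+\Pr(|\Pi-1|>\gamma)^{1/2}$. Since $\gamma$ is arbitrary, the proposition follows.
\end{proof}

\end{document}
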